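\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\TT}{\mathbb T}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}

\title{Quantum cohomology under extremal transitions}
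\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the quantum cohomology of a smoothing $X$ of a projective variety with that of an arbitrary projective crepant resolution $Y$, in any dimension. We construct an $I$-function for $Y$ and continue it analytically. We prove that a constant linear image of it tends to the big ambient $J$-function of $X$, modulo classes supported on the singular locus of the total space of the smoothing. When the total space is smooth, this is the full limit formula for extremal transitions. In particular, the formula holds for zero loci of globally generated vector bundles on any smooth projective variety. We also give applications to isolated singularities and to log crepant pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}

Two smooth projective varieties $Y$ and $X$ are related by an \emph{extremal transition} if $Y$ is a crepant resolution, and $X$ is a smoothing, of the same variety $X_0$. Morrison \cite{Mo} predicted that mirror symmetry reverses such transitions. The quantum cohomology of $X$ should therefore appear at a special point of the K\"ahler moduli space of $Y$, far from the large radius limit. Ruan \cite{Ru} posed the general problem of relating the two theories, and Mi \cite[Conjecture 1.1]{Mi2} formulated a conjecture in terms of quantum D-modules. The cases proved in \cite{Mi1}, \cite{Mi2} and \cite{MS} rest on a \emph{limit formula}
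\begin{equation}\label{eq:expected}
I_X=\lim_{x\to 0}\LL\circ\bar I_Y .
\end{equation}
Here $\bar I_Y$ is an analytic continuation of an $I$-function of $Y$, and $\LL$ is a constant linear map.

The same formula arises in relative Gromov--Witten theory. You \cite{Y1} compared the relative quantum cohomology of log-K-equivalent pairs under toric wall-crossings. For smooth divisors his comparison needs an analytic continuation followed by a specialization, and he relates this to an extremal transition between the two divisors.

The known proofs of \eqref{eq:expected} use explicit hypergeometric series. For a general crepant resolution no such series is available, and even the analytic continuation has to be constructed. The purpose of this paper is to prove \eqref{eq:expected} without an explicit description of the resolution.

\subsection{Set-up}\label{sec:intro-setup}

We work over $\CC$. We write $H(V)$ for the even rational cohomology of $V$, graded by half the real degree. By an extremal transition we mean a diagram
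\[
Y\xrightarrow{\ \pi\ }X_0=f^{-1}(0)\subset\cX\xrightarrow{\ f\ }B
\]
of projective varieties such that:
\begin{itemize}
\item $B$ is smooth of dimension $c\geq1$, and $\cX$ is Gorenstein of dimension $n+c$ with canonical singularities;
\item the general fibre $X$ of $f$ is smooth, and the scheme-theoretic fibre $X_0$ is a normal variety of dimension $n$;
\item $\pi$ is a crepant resolution.
\end{itemize}
Every projective smoothing of a Gorenstein variety with a projective crepant resolution can be put in this form. Take for $B$ a curve mapping to the Hilbert scheme, and resolve the total space away from $X_0$. Near $X_0$ the total space is Gorenstein with rational singularities \cite{El}, hence canonical. We allow $c>1$ because a larger family often has a smooth total space.

Let $\iota:X\to\cX^{\reg}$ be the inclusion into the smooth locus. Fix a homogeneous basis $\{\phi_l\}$ of $H(\cX)$ and put $\tau=\sum\tau_l\phi_l$. We record curves by their classes in $H_2(\cX,\ZZ)/\text{torsion}$. The symbol $Q^d$ denotes a monomial in the corresponding Novikov variables and in the $\tau_l$. The big ambient $J$-function of $X$ is
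\[
J_X=1+\frac{\tau}{z}+\cdots=\sum_dQ^dJ_{X,d}(z).
\]
As usual, $\deg z=1$, $\deg\tau_l=1-\deg\phi_l$, and the Novikov variables are graded by $c_1(\cX)$.

\subsection{Results}

\begin{theorem}\label{thm:main}
For every extremal transition there are a $\pi$-ample class $A$ on $Y$ and a series
\[
I_Y=y^{A/z}\sum_dQ^dI_{Y,d}(y,z),\qquad I_{Y,d}\in H(Y)_\CC[z^{\pm1}](\!(y)\!),
\]
with the following properties.
\begin{enumerate}
\item The sum $\sum_dQ^dI_{Y,d}$ lies on Givental's cone of $Y$, where a curve $\gamma$ is recorded by $y^{A\cdot\gamma}Q^{\pi_*\gamma}$. It is homogeneous of degree $0$ with $\deg y=0$. It involves only classes that are effective in $X_0$, and $I_{Y,0}=1+O(y)$.
\item Each $I_{Y,d}$ converges for small $y\neq0$. There is a finite set $\Sigma\subset\PP^1$, independent of $d$, such that $y^{A/z}I_{Y,d}$ continues meromorphically along every path in $\PP^1\setminus\Sigma$.
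\item Put $x=1/y$. Let $\bar I_Y$ be the continuation along a path that ends on a ray to $x=0$, with finitely many directions excluded. There is an $H(\cX)[z^{\pm1}]$-linear map
\[
\LL:H(Y)_\CC[z^{\pm1}]\longrightarrow H(\cX^{\reg})_\CC[z^{\pm1}],
\]
homogeneous of degree $c$, such that each $Q^d$-coefficient of $\LL\bar I_Y$ has an asymptotic expansion in non-negative integer powers of $x$, and
\[
\lim_{x\to0}\LL\,\bar I_Y=\iota_*J_X .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
If $\cX$ is smooth, then $\iota_*J_X$ determines $J_X$. Indeed, $J_X$ is monodromy invariant. By \cite{De}, the invariant classes are restricted from $\cX$ and the Poincar\'e pairing is non-degenerate on them, so $\iota_*$ is injective on them.
\end{remark}

\begin{remark}
Suppose that $-K_{X_0}$ is nef, as in the Calabi--Yau and Fano cases, and set $\tau=0$. By homogeneity, $I_Y$ is then a scalar multiple of the $J$-function of $Y$ at a point of $H^{\leq2}(Y)$. Thus $y$ is a mirror coordinate for the small quantum cohomology of $Y$.
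\end{remark}

\subsubsection{Complete intersections}

\begin{theorem}\label{thm:ci}
Let $\mathcal V$ be a globally generated vector bundle on a smooth projective variety $P$. Let $X_0$ and $X$ be zero loci of regular sections of $\mathcal V$, with $X_0$ a normal variety and $X$ smooth. Let $i:X\to P$ be the inclusion. For every projective crepant resolution $Y\to X_0$, Theorem \ref{thm:main} holds with $P$ in place of both $\cX$ and $\cX^{\reg}$, and with $\LL$ of degree $\operatorname{rk}\mathcal V$:
\[
\lim_{x\to0}\LL\,\bar I_Y=i_*J_X .
\]
\end{theorem}

There is no condition on the canonical class, on the dimension of $\Sing X_0$, or on the exceptional locus. The resolution need not be induced by a smooth blow-up of $P$.

\subsubsection{Isolated singularities}

\begin{theorem}\label{thm:isolated}
For any extremal transition, let $\alpha\in H(\cX)$ restrict to zero on $\Sing\cX$. Then there is a linear form $\LL_\alpha$ on $H(Y)_\CC[z^{\pm1}]$ with
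\[
\lim_{x\to0}\LL_\alpha\bar I_Y=\int_X\alpha\cup J_X .
\]
If $X_0$ has isolated singularities, then $\cX$ can be chosen so that this applies to every $\alpha$ of positive degree. In that case it recovers all genus zero primary invariants of $X$ of non-zero degree with insertions from $H(\cX)$.
\end{theorem}

Here the singularities need not be complete intersections. Consequences for quantum D-modules and for log crepant pairs are given in Corollaries \ref{cor:dmod} and \ref{cor:pairs}.

\subsubsection{The method}

We realize $Y$ as a complete intersection in a smooth modification $W$ of $\cX\times\PP^1$. A quantum Lefschetz theorem without convexity gives a single series on $W$ that produces both $I_Y$ and $J_X$. Inversion of adjunction and a dimension count show that the differential equation of $I_Y$ has rational coefficients. Finally, shift operators for the $\CC^*$-action on $W$ give approximate solutions of this equation at $x=0$, to every order, with constant term $\iota_*J_X$.

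\subsection{Connection to other works}

\subsubsection{Transitions}

Li and Ruan \cite{LR} treated small transitions of threefolds. Conifold and determinantal transitions are discussed further in \cite{LLW}. Iritani and Xiao \cite{IX} computed toric degenerations of three flag varieties. Mi \cite{Mi1}, \cite{Mi2} proved \eqref{eq:expected} for examples of Type II transitions of threefolds. Lee, Wang and Wang \cite{LWW} treated Type II transitions of threefolds in general, using local B-models.

The closest work is that of Mi and Shoemaker \cite{MS}. They treat hypersurfaces in toric Deligne--Mumford stacks, with the resolution induced by the blow-up of a toric substack. You \cite{Y1} extended their method to toric discrepant resolutions. For varieties, Theorem \ref{thm:ci} removes the toric assumptions on the ambient space and on the resolution, and allows any codimension.

\subsubsection{Techniques}

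The deformation to the normal cone in Section \ref{sec:ql} was used for quantum Lefschetz by Fan and Lee \cite{FL}. We analyse it with the recursion of Givental and Brown \cite{Br} and the theorem of Coates and Givental \cite{CG}. Related mirror theorems without convexity or nefness are due to Wang \cite{Wa} and You \cite{Y2}. Section \ref{sec:limit} applies shift operators and then restricts to a general fibre of a master space. This is the discrete Fourier transform from Iritani's work on blow-ups \cite{Ir}.

\subsection{Future directions}

We do not prove Mi's conjecture in its entirety. If $\cX$ is singular, Theorem \ref{thm:main} does not see the classes of $X$ that vanish when pushed forward to $\cX^{\reg}$. The expansion at $x=0$ is only shown to be asymptotic, so we obtain invariance under the formal monodromy. It converges whenever $x=0$ is a regular singular point, but we do not prove regularity. We also do not address the maximality statement of \cite{Mi2}, or the compatibility with pairings and $\hat\Gamma$-integral structures proved in the toric case in \cite{MS}.

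\section{Givental formalism}\label{sec:givental}

For a divisor class $\chi$ and $k\in\ZZ$, put
\[
(\chi)_k=\frac{\prod_{m\leq k}(\chi+mz)}{\prod_{m\leq0}(\chi+mz)} .
\]
We set $1/N!=0$ and $\binom{\cdot}{N}=0$ for $N<0$.

Let $V$ be smooth and projective, with a fixed morphism to a projective variety. We count only the curves contracted by this morphism, and call them \emph{vertical}. This amounts to setting some Novikov variables to zero.

We fix a lattice $\Gamma$, a homomorphism $H_2(V,\ZZ)\to\Gamma$, and a closed convex cone in $\Gamma_{\mathbb R}$ containing the vertical curves. We assume that some $\omega:\Gamma\to\ZZ$ is positive on the non-zero points of this cone. Let $\Gamma_+$ be the set of its lattice points. A \emph{degree function} for $p\in H^2(V)$ is a homomorphism $\Gamma\to\ZZ$ that sends each vertical curve $\gamma$ to $p\cdot\gamma$. A \emph{series} is a sum $\sum_\beta q^\beta v_\beta$ with $v_\beta\in H(V)[z^{\pm1}]$ that has finitely many terms below each level of $\omega$.

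Let $I$ be a series supported on $\Gamma_+$ with constant term $1$. Let $\mathbf t(z)=[zI-z]_+$ be the polynomial part of $zI-z$. We say that $I$ \emph{lies on the cone} of $V$ if
\begin{equation}\label{eq:cone}
zI=z+\mathbf t(z)+\sum_{l,\gamma}\frac{q^\gamma}{l!}\,\mathrm{ev}_{0*}\left(\frac{[\overline{\mathcal M}_{0,l+1}(V,\gamma)]^{\mathrm{vir}}}{z-\psi_0}\prod_{i=1}^l\mathrm{ev}_i^*\mathbf t(-\psi_i)\right),
\end{equation}
where the sum is over vertical classes in the stable range. We say that $I$ lies on the cone \emph{at $\beta$} if the coefficients of $q^\beta$ agree. This condition leaves $[zI_\beta]_+$ free, and determines the rest of $I_\beta$ from the coefficients at proper summands of $\beta$.

We use three standard facts; see \cite{Gi}, \cite{CG}, \cite{CCIT} and \cite[Section 2]{Ir}. Let $I$ lie on the cone.
\begin{enumerate}
\item[(G1)] There is $\sigma\in H(V)[\![\Gamma_+]\!]$, without constant term, such that the tangent space $T_I$ of the cone consists of the series $\MM(\sigma)g$, where $g$ has coefficients in $H(V)[z]$. Here $\MM(\sigma)$ is the fundamental solution, which is the identity plus terms in $\Gamma_+\setminus0$. We have $I\in T_I$. Every element of $T_I$ that is supported on $\Gamma_+$ and has constant term $1$ lies on the cone.
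\item[(G2)] If $I$ depends on a parameter $s$, then $z\partial_s$ preserves the family of spaces $T_I$. By the divisor equation, the operator $\theta_p$ that multiplies $v_\beta$ by $p+z\,p(\beta)$ also preserves $T_I$, for every class $p$ and every degree function $p(\cdot)$.
\item[(G3)] Let $\chi$ be the equivariant first Chern class of a line bundle on $V$, on whose fibres an auxiliary $\CC^*$ acts with non-zero weight. Let $a(\cdot)$ be a degree function for this bundle. Then $\sum q^\beta I_\beta/(\chi)_{a(\beta)}$, expanded at $z=0$, lies on the cone twisted by the inverse Euler class of the bundle.
\end{enumerate}
Fact (G3) is the hypergeometric modification of \cite{CG}, \cite{CCIT}. Their proof applies to any degree function. It writes the modification as the quantum Riemann--Roch operator composed with an operator $\exp(\varphi(\theta_\chi,z)/z)$, and the latter preserves the cone by (G2).

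We also allow $\TT=\CC^*$ to act on $V$, with parameter $\lambda$ of degree $1$. Then $H(V)$ denotes equivariant cohomology, and the coefficients of a series lie in $H(V)(\!(z^{-1})\!)$. Modulo $\lambda^{N+1}$ this is the non-equivariant fibrewise theory of the associated $V$-bundle over $\PP^N$. It therefore suffices to prove the results of the next section non-equivariantly.

\section{Quantum Lefschetz without convexity}\label{sec:ql}

\subsection{One subvariety}

Let $\delta_1,\dots,\delta_s\in H^2(V)$ have a common degree function $k$. Suppose that $V=V_0\supset\cdots\supset V_s=Z$, where $V_l$ is a smooth, possibly empty, divisor of class $\delta_l$ in $V_{l-1}$. We call this a \emph{flag} for $i:Z\to V$. Put
\[
\Pi(\beta)=\prod_l\prod_{m=1}^{k(\beta)}(\delta_l+mz)\ \text{ if }k(\beta)\geq0,\qquad
\Pi(\beta)=\prod_l\prod_{m=k(\beta)+1}^{-1}(\delta_l+mz)\ \text{ if }k(\beta)<0 .
\]

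\begin{definition}
Series $v$ on $V$ and $v'$ on $Z$ are \emph{compatible at $\beta$} if
\[
v'_\beta=\Pi(\beta)\,i^*v_\beta\ \text{ when }k(\beta)\geq0,\qquad
v_\beta=i_*\bigl(\Pi(\beta)\,v'_\beta\bigr)\ \text{ when }k(\beta)<0 .
\]
\end{definition}

\begin{lemma}\label{lem:ql}
Let $I$ and $I'$ be series on $V$ and $Z$, supported on $\Gamma_+$ and with constant term $1$. Let $\beta\in\Gamma_+\setminus0$. Suppose that $I$ and $I'$ are compatible and lie on their cones at every $\gamma$ with $\omega(\gamma)<\omega(\beta)$, and that they are compatible at $\beta$.
\begin{enumerate}
\item If $k(\beta)\geq0$ and $I$ lies on its cone at $\beta$, then so does $I'$.
\item If $k(\beta)<0$ and $I'$ lies on its cone at $\beta$, then so does $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a divisor.} Define a series on each $V_l$ by restricting $I_\gamma$ if $k(\gamma)\geq0$ and by pushing forward $I'_\gamma$ if $k(\gamma)<0$, with the corresponding factors of $\Pi$. Consecutive series are compatible. By induction on $\omega$, the case $s=1$ then implies the general case. So let $Z=D$ be a divisor.

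\emph{Step 2: localization.} Let $\widehat V=\Bl_{D\times0}(V\times\mathbb A^1)$, with an auxiliary $\CC^*$ acting on $\mathbb A^1$ with weight $\nu$. The evaluation maps are proper, so \eqref{eq:cone} defines the cone of $\widehat V$ over $\QQ[\nu]$.

The fixed locus has two parts. One is the strict transform of $V\times0$, with normal class $\chi_V=\nu-D$. The other is a copy of $D$, with normal classes $\nu$ and $\chi_D=D-\nu$. They are joined by the fibres of the exceptional divisor, which have normal bundle $\cO^{\dim D}\oplus\cO(-1)$. By Mayer--Vietoris on the central fibre, a class on $\widehat V$ is a pair in $H(V)[\nu]\times H(D)[\nu]$ whose restrictions to $D$ agree at $\nu=D$.

We record a curve by $(\gamma,a)\in\Gamma\oplus\ZZ$, where $a$ is its intersection number with the fixed divisor $V$. We use the cone $\gamma\in\Gamma_+$, $a\geq-C\omega(\gamma)$, with $C$ large.

Let $F$ lie on the cone of $\widehat V$, and let $\{\Phi,\Phi'\}=\{V,D\}$. Virtual localization \cite{GP}, \cite{Br}, \cite{FL} gives the following.
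\begin{itemize}
\item[(a)] The coefficients of $F^\Phi=F|_\Phi$ are rational in $z$. Their poles are at $0$, at $\infty$, and at $\chi_\Phi+mz=0$ for $m\geq1$.
\item[(b)] The expansion of $F^\Phi$ at $z=0$ lies on the cone of $\Phi$ twisted by the inverse Euler class of its normal bundle.
\item[(c)] The principal part of $F^\Phi_{\gamma,a}$ at $\chi_\Phi+mz=0$ is the push-forward along $D\to\Phi$ of
\begin{equation}\label{eq:recursion}
\frac1{\chi_\Phi+mz}\left[\frac{N^\Phi_m\;F^{\Phi'}_{\gamma,a-m}|_D}{m!\,z^m\,(\chi_\Phi)_{m-1}}\right]_{z=-\chi_\Phi/m},
\end{equation}
where $N^V_m=\prod_{j=1}^{m-1}(D-jz)$ and $N^D_m=\prod_{j=0}^{m-1}(\nu-jz)$.
\end{itemize}
In (c) the distinguished marked point lies on a degree $m$ cover of a fibre. The denominator comes from the tangent bundle of the fibre. The numerator $N_m^\Phi$ comes from $H^1(\cO(-m))$ and, when $\Phi=D$, from the normal class $\nu$.

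\emph{Step 3: a candidate.} Consider only those $\gamma$ with $\gamma=\beta$ or $\omega(\gamma)<\omega(\beta)$. Write $k=k(\gamma)$ and $p=k+a$, and define
\[
F^V_{\gamma,a}=\binom{D/z+k}{p}\frac{I_\gamma}{(\nu-D)_a},\qquad
F^D_{\gamma,a}=\binom{\nu/z}{a}\frac{I'_\gamma}{(D-\nu)_p}.
\]
Expanded at $z=\infty$, both are polynomial in $\nu$. By compatibility, on $D$ and at $\nu=D$ both become $I'_\gamma\prod_{j=0}^{a-1}(D-jz)/(a!\,p!\,z^{a+p})$. Hence they define a series $F$ on $\widehat V$, and it satisfies (a).

It also satisfies (c). For $a\geq1$, compatibility gives
\[
F^V_{\gamma,a}=i_*\frac{I'_\gamma\prod_{j=1}^{a-1}(D-jz)}{p!\,z^p\,(\nu-D)_a}
\]
for either sign of $k$. Use $(mz)_{N-m}=N!\,z^{N-m}/m!$, and substitute $\nu=D-mz$ if $\Phi=V$ and $\nu=D+mz$ if $\Phi=D$. The bracket in \eqref{eq:recursion} becomes, respectively,
\[
\frac{I'_\gamma\prod_{j=1}^{a-1}(D-jz)}{p!\,(a-m)!\,z^{p+a-m}(\chi_V)_{m-1}}
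\qquad\text{and}\qquad
\frac{I'_\gamma\prod_{j=0}^{a-1}(\nu-jz)}{a!\,(p-m)!\,z^{p+a-m}(\chi_D)_{m-1}},
\]
where the second computation uses compatibility. These are the coefficients of $1/(\chi_\Phi+mz)$ in $F^V_{\gamma,a}$ and $F^D_{\gamma,a}$.

If $I$ lies on its cone, then $F^V$ satisfies (b). Indeed, let $\zeta$ be the variable that records $a$. By the divisor equation, $\sum q^\gamma\zeta^{-k}(1+\zeta)^{D/z+k}I_\gamma$ lies on the cone of $V\subset\widehat V$, and $F^V$ is its modification (G3). Similarly, $F^D$ is the modification of $(1+\zeta)^{\nu/z}I'$. By the string equation, it satisfies (b) if $I'$ lies on its cone. The trivial summand of the normal bundle of $D$ does not change the twisted cone.

\emph{Step 4: comparison.} Let $\widetilde F$ be the point on the cone of $\widehat V$ with $[z\widetilde F]_+=[zF]_+$. Suppose that $F$ and $\widetilde F$ agree at all proper summands of some index. Let $\Delta$ be the coefficient of $z(F-\widetilde F)$ at that index. By (a) and (c), $\Delta^\Phi$ has a pole only at $z=0$, and it vanishes at $z=\infty$. If $F^\Phi$ satisfies (b) at this index, then there is no pole at $0$ either, so $\Delta^\Phi=0$.

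Now put $k=k(\beta)$. In case (1), let $I'_\beta-\varepsilon$ be the coefficient that puts $I'$ on its cone at $\beta$, where $[z\varepsilon]_+=0$. This correction first affects $F^D$ at $(\beta,0)$. By induction, $F=\widetilde F$ at all proper summands of $(\beta,0)$. At $(\beta,0)$ we have $\Delta^V=0$, and $\Delta^D$ is the principal part at $z=0$ of $z\varepsilon/(D-\nu)_k$. So $\Delta^D$ contains no positive powers of $\nu$. But $\Delta$ is a class on $\widehat V$, so $\Delta^D$ is a polynomial in $\nu$ divisible by $\nu-D$. Hence $\Delta^D=0$ and $\varepsilon=0$.

In case (2), correct $I_\beta$ in the same way, and consider the index $(\beta,-k)$. There $\Delta^V$ is the principal part at $z=0$ of $z\varepsilon/(\nu-D)_{-k}$. It contains only negative powers of $\nu$, and it is a polynomial in $\nu$. Again $\varepsilon=0$.
\end{proof}

\subsection{Several subvarieties}

Let $Z_0,\dots,Z_r\subset V$ be smooth and meet transversally. Put $Z_S=\bigcap_{j\in S}Z_j$, with $Z_\emptyset=V$. For each $j$, fix classes $\delta_{j,l}$ with a common degree function $k_j$, and let $\Pi_j$ be the associated product. Assume that $Z_{S\cup j}\subset Z_S$ has a flag with these classes whenever $j\notin S$.

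A \emph{system} is a collection of series $v^S$ on the $Z_S$ such that $v^S$ and $v^{S\cup j}$ are compatible at every $\beta$. Put $S(\beta)=\{j:k_j(\beta)<0\}$. By transversality, the coefficients of a system at $\beta$ are freely determined by $v_\beta^{S(\beta)}$. To obtain $v^S_\beta$, restrict this class to $Z_{S\cup S(\beta)}$, push it forward to $Z_S$, and multiply by $\Pi_j(\beta)$ for all $j$ in the symmetric difference of $S$ and $S(\beta)$.

\begin{proposition}\label{prop:system}
Choose $p_\beta\in H(Z_{S(\beta)})[z]$ for each $\beta\in\Gamma_+\setminus0$. There is a unique system $I$ such that every $I^S$ lies on the cone of $Z_S$ and $[zI_\beta^{S(\beta)}]_+=p_\beta$.
\end{proposition}

\begin{proof}
We use induction on $\omega(\beta)$. Equation \eqref{eq:cone} on $Z_{S(\beta)}$ determines $I_\beta^{S(\beta)}$, and hence every $I_\beta^S$. Lemma \ref{lem:ql}(1) shows that $I^{S\cup S(\beta)}$ lies on its cone at $\beta$. Lemma \ref{lem:ql}(2) then shows the same for $I^S$.
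\end{proof}

\section{Set-up}\label{sec:setup}

We return to an extremal transition. We may assume that $0\in B$ is the zero scheme of $c$ sections $b_1,\dots,b_c$ of a line bundle $\mathcal E$. To arrange this, take general very ample divisors through $0$. Their other common points are reduced and have smooth fibres, and we blow up these points and fibres. The theorem for the new family implies the theorem for the old one, by push-forward. Let $\epsilon=f^*c_1(\mathcal E)$. Then
\begin{equation}\label{eq:epsilon}
\epsilon^c\cup\alpha=\iota_*\iota^*\alpha\qquad\text{for }\alpha\in H(\cX^{\reg}).
\end{equation}
Let $\TT$ act on $\PP^1$, with coordinate $t$, so that the tangent weight at $t=0$ is $\lambda$.

\begin{proposition}\label{prop:W}
There are a smooth projective $\TT$-variety $W$, an equivariant birational morphism $\rho:W\to\cX\times\PP^1$, an invariant divisor $A$ supported over $X_0\times0$, and an invariant simple normal crossings divisor $G=\sum_{j=1}^rG_j$, with the following properties.
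\begin{enumerate}
\item The morphism $\rho$ is an isomorphism over $(\cX^{\reg}\times\PP^1)\setminus(X_0\times0)$, and $G$ does not meet this open set. The strict transform $M$ of $\cX\times0$ is smooth and fixed by $\TT$.
\item There is a flag $W\supset M\supset M_1\supset\cdots\supset M_c=Y$, with classes $A+[t=0]$ and $A+\epsilon$ ($c$ times), that is transversal to all strata of $G$. We have $Y\cap G=\emptyset$ and $\rho|_Y=\pi$, and $A|_Y$ is $\pi$-ample.
\item $K_W=\rho^*K_{\cX\times\PP^1}-(c+1)A+\sum_ja_jG_j$, with all $a_j\geq0$.
\item Some ample class on $W$ is the sum of a positive multiple of $A$, a combination of the $G_j$, and a pull-back under $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Y=\Bl_{\mathfrak a}X_0$. Let $\mathfrak i=(t,b_1,\dots,b_c)$ be the ideal of $X_0\times0$ in $\cX\times\PP^1$, and let $\mathfrak b\supset\mathfrak i$ be the preimage of $\mathfrak a$. By the Artin--Rees lemma, there is $N\geq1$ with $\mathfrak b^m\cap\mathfrak i\subset\mathfrak b^{m-N}\mathfrak i$ for all $m\geq N$. Put $\mathfrak j=\mathfrak b^N+\mathfrak i$. Since $\mathfrak j^m=\mathfrak b^{Nm}+\mathfrak i\,\mathfrak j^{m-1}$, we obtain
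\begin{equation}\label{eq:rees}
\mathfrak j^m/\mathfrak i\,\mathfrak j^{m-1}=\mathfrak a^{Nm}\qquad(m\geq1).
\end{equation}

Let $\overline W$ be the blow-up of $\mathfrak j$, and let $-A$ be its exceptional Cartier divisor. The generators of $\mathfrak i$ give a section $s_0$ of $\cO(A)\otimes\cO_{\PP^1}(1)$ and sections $s_1,\dots,s_c$ of $\cO(A)\otimes\mathcal E$. By \eqref{eq:rees}, their common zero scheme is $Y$. Since $Y$ is smooth of codimension $c+1$, the variety $\overline W$ is smooth along $Y$, and the $s_i$ are part of a local coordinate system there.

Let $W\to\overline W$ be the functorial resolution of \cite[Theorem 3.36]{Ko}, and let $G$ be the preimage of the singular locus. It is a composite of blow-ups with centres over the singular locus, which gives (4). The divisor $\{s_0=0\}\subset\overline W$ is the strict transform of $\cX\times0$. It has an open neighbourhood that is the total space of a line bundle over it. The resolution commutes with smooth morphisms, so $M=\{s_0=0\}\subset W$ is smooth and transversal to the strata of $G$. This gives (1). After a general linear change of the $b_i$, Bertini's theorem gives (2), with $M_l=\{s_0=\dots=s_l=0\}$.

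For (3), write $K_W=\rho^*K_{\cX\times\PP^1}-(c+1)A+\sum a_EE$, where $E$ runs over all $\rho$-exceptional divisors. The integers $a_E$ are the discrepancies of the pair $(\cX\times\PP^1,\mathfrak j^{c+1})$. We claim that this pair is klt.

This is clear away from $X_0\times0$. Near $X_0\times0$, the generators of $\mathfrak i$ cut out a chain $X_0=P_0\subset\cdots\subset P_{c+1}=\cX\times\PP^1$ of normal Gorenstein varieties. The variety $P_0$ is klt, because it has a crepant resolution. If $(P_l,\mathfrak j^l)$ is klt, then $(P_{l+1},P_l+\mathfrak j^l)$ is plt by inversion of adjunction \cite[Theorem 5.50]{KM}. The equation of $P_l$ lies in $\mathfrak j$, and $\mathfrak j$ does not vanish along $P_l$. Hence $(P_{l+1},\mathfrak j^{l+1})$ is klt. This proves the claim, so all $a_E\geq0$.

By adjunction and crepancy, the effective divisor $\sum a_EE|_Y$ is linearly trivial. So $a_E=0$ whenever $E$ meets $Y$. It remains to see that every exceptional divisor $E\subset\overline W$ meets $Y$. Otherwise the sections $s_0,\dots,s_c$ would give a finite morphism $E\to V(\mathfrak a)\times\PP^c$. This is impossible, since $\dim E=n+c$ and $\dim V(\mathfrak a)<n$.
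\end{proof}

\section{The $I$-function and its analytic continuation}\label{sec:I}

\subsection{The $I$-function}

We apply Section \ref{sec:ql} equivariantly to $W$, with $Z_0=Y$ and $Z_j=G_j$. A curve is vertical if it is contracted by $W\to B\times\PP^1$. An element of $\Gamma$ is a triple $\beta=(k,m,d)$, where $k\in\ZZ$ is the degree of $A$, the vector $m\in\ZZ^r$ lists the degrees of the $G_j$, and $d$ is the exponent of $Q$.

Let $\Gamma_+$ be given by the closed cone generated by the vertical curves and the exponents of the $\tau_l$. Proposition \ref{prop:W}(4) provides $\omega$, with $\omega(1,0,0)>0$. We write $e_0,e_1,\dots,e_r$ for the unit vectors in $(k,m)$, and $y=q^{e_0}$.

By Proposition \ref{prop:W}(3), the class $c_1(Z_S)$ has the degree function
\begin{equation}\label{eq:degree}
c_S(\beta)=\deg Q^d-\sum_{j=1}^ra_jm_j-\sum_{j\in S\setminus0}m_j+\begin{cases}(c+1)k,&0\notin S,\\0,&0\in S.\end{cases}
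\end{equation}
A system $v$ is \emph{homogeneous of degree $s$} if each $v^S_\beta$ has degree $s-c_S(\beta)$.

Let $I$ be the system of Proposition \ref{prop:system} with $p_\beta=\phi_l$ when $q^\beta=\tau_l$, and $p_\beta=0$ otherwise. It is homogeneous of degree $0$. The subvariety $X\times0\subset W$ is a smooth fibre of $W\to B\times\PP^1$ and is disjoint from $Y\cup G$. So $I^\emptyset$ restricts to the point on the cone of $X$ with $\mathbf t=\tau$:
\begin{equation}\label{eq:restrictX}
I^\emptyset|_{X\times0}=J_X .
\end{equation}

For any system $v$, let $\bar v$ be the part of $v^{\{0\}}$ with $m=0$. Since $Y\cap G=\emptyset$, the series $v^{\{0\}}$ has no terms with some $m_j<0$, and curves in $Y$ have $m=0$. Hence $\bar I$ lies on the cone of $Y$. The torus acts trivially on $Y$, so $\lambda$ is only a parameter, and each coefficient of $\bar I$ is polynomial in it. Fix a transcendental number $\mu\in\CC$ and define
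\[
I_Y=y^{A/z}\,\bar I\big|_{\lambda=\mu z}.
\]

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We have $\bar I|_{\lambda=\mu z}=(e^{\mu z\partial_\lambda}\bar I)|_{\lambda=0}$. This lies on the cone by (G1) and (G2). Homogeneity follows from \eqref{eq:degree}, and $I_{Y,0}=1+O(y)$ follows from $\omega(e_0)>0$.

Suppose that the curve class in $d$ is not effective in $X_0$. Then $I_\beta$ vanishes over a Zariski neighbourhood of $0\in B$, by induction on $\omega(\beta)$. Indeed, each term of \eqref{eq:cone} contains either a lower coefficient of the same kind or a moduli space with no curves over $0$. So such $d$ do not occur in $I_Y$.
\end{proof}

\subsection{The fibrewise D-module}

Write $I=\sum_dQ^dI_d$. Each $I_d$ is a system indexed by $(k,m)$. The system $I_0$ lies on the cones for the curves contracted by $\rho$.

\begin{definition}
Let $\cT$ be the space of systems $v$, indexed by $(k,m)$, such that $v^S\in T_{I_0^S}$ for every $S$.
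\end{definition}

Since the curves are contracted by $\rho$, the space $\cT$ is a module over $H(\cX)[\lambda,z]$. By (G2), it is preserved by $\theta=\theta_A$. It is also preserved by the commuting operators $x,u_1,\dots,u_r$ defined by
\[
(xv)^S=\begin{cases}y^{-1}(\theta+[t=0])(\theta+\epsilon)^c\,v^S,&0\notin S,\\ y^{-1}v^S,&0\in S,\end{cases}
\qquad
(u_jv)^S=\begin{cases}q^{e_j}v^S,&j\notin S,\\ \theta_{G_j}(q^{e_j}v^S),&j\in S.\end{cases}
\]
These preserve compatibility by the definition of $\Pi$. Where the degree passes between $-1$ and $0$, one uses that $i_*i^*$ and $i^*i_*$ are multiplication by the product of the classes in the flag. The operator $x$ has degree $0$. Put $\cT'=\sum_ju_j\cT$. Then
\begin{equation}\label{eq:bar}
\overline{xv}=y^{-1}\bar v,\qquad\overline{\theta v}=(A+zy\partial_y)\bar v,\qquad\bar v=0\ \text{ for }v\in\cT'.
\end{equation}

\begin{lemma}\label{lem:basis}
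Let $\beta=(k,m)$, and let $\alpha\in H(Z_{S(\beta)})[z]$ be homogeneous. There is a homogeneous $\mathsf v(\beta,\alpha)\in\cT$, supported on $\beta+\Gamma_+$, whose coefficient at $\beta$ on $Z_{S(\beta)}$ is $\alpha$. If $S(\beta)\neq\emptyset$, it restricts to zero on $X\times0$.
\end{lemma}

\begin{proof}
Add to the lattice of $(k,m)$ a free generator, with variable $s$, on which the degree functions take the same values as on $\beta$. Apply Proposition \ref{prop:system} with polynomial part $\alpha$ at this generator and $0$ elsewhere. This deforms $I_0$ to a system $I(s)$. Put $\mathsf v(\beta,\alpha)=q^\beta z\partial_sI(s)|_{s=0}$. If $S(\beta)\neq\emptyset$, then $I(s)$ restricts to $1$ on $X\times0$, as in \eqref{eq:restrictX}.
\end{proof}

Let $\{\alpha_i\}$ be a homogeneous basis of the non-equivariant cohomology $H(Y)$, and put $w_i=\mathsf v(-e_0,\alpha_i)$. Then
\begin{equation}\label{eq:wi}
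\bar w_i=y^{-1}\bigl(\alpha_i+O(y)\bigr),\qquad w_i^\emptyset|_{X\times0}=0 .
\end{equation}

\begin{proposition}\label{prop:finite}
For every homogeneous $v\in\cT$ there are $h_v\in\QQ[x]\setminus0$ and $p_{v,i}\in\QQ[x,\lambda,z]$ such that
\begin{equation}\label{eq:relation}
h_v\,v-\sum_ip_{v,i}\,w_i\in\cT'.
\end{equation}
\end{proposition}

\begin{proof}
Let $\cT''=\cT'+\sum_i\QQ[x,\lambda,z]w_i$. It suffices to show that the homogeneous elements of degree $s$ have a finite-dimensional image in $\cT/\cT''$. Indeed, $x$ acts on this image, so some non-zero polynomial in $x$ annihilates it.

Let $v$ have degree $s$, and let $\beta=(k,m)$ be an index with $v_\beta\neq0$ and $\omega(\beta)$ minimal. By (G1), the class $\alpha=v^{S(\beta)}_\beta\neq0$ is polynomial in $z$. We cancel it in one of three ways.
\begin{itemize}
\item Some $m_j>0$. Then $S(\beta-e_j)=S(\beta)$, and we subtract $u_j\mathsf v(\beta-e_j,\alpha)$.
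\item All $m_j\leq0$, and $k<0$. Since $Z_{S(\beta)}$ is non-empty and $Y\cap G=\emptyset$, we have $m=0$. We subtract a $\QQ[\lambda,z]$-combination of the $x^{-k-1}w_i$.
\item All $m_j\leq0$, and $k\geq0$. We subtract $\mathsf v(\beta,\alpha)$.
\end{itemize}
Each step creates new terms only at larger $\omega$. So the process converges, and it uses each index at most once.

The terms of the first kind sum to an element of $\cT'$. There are finitely many terms of the second kind, because $\omega$ is bounded below on the indices used and $\omega(e_0)>0$. For the third kind, $\deg\alpha\geq0$ and \eqref{eq:degree} give
\[
(c+1)k+\sum_j(a_j+1)|m_j|\leq s .
\]
Since $a_j\geq0$, this leaves finitely many $\beta$, each with a finite-dimensional space of $\alpha$.
\end{proof}

The next lemma reduces all coefficients of $I$ to the fibrewise theory.

\begin{lemma}\label{lem:coeff}
For each $d$ there is $N_d\geq0$ such that $v_d=z^{N_d}I_d$ is a homogeneous element of $\cT$.
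\end{lemma}

\begin{proof}
Let $L$ be an ample class on $\cX$. Let $|d|$ be the $L$-degree of $Q^d$ plus its total degree in $\tau$. This is a degree function for $L$. By (G1) and (G2), the system
\[
\prod_{i=0}^{|d|-1}(\theta_L-iz)^{n+c+1}\,I
\]
is tangent to the cones at $I$. It has no terms $Q^{d'}$ with $|d'|<|d|$, because $L^{n+c+1}=0$. By (G1), its coefficient of $Q^d$ lies in $\cT$. This coefficient is $\prod_{i=1}^{|d|}(L+iz)^{n+c+1}I_d$, and the factor in front divides a power of $z$ in $H(\cX)[z]$.
\end{proof}

\subsection{Analytic continuation}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By homogeneity we may set $z=1$ and $\lambda=\mu$. By \eqref{eq:bar} and \eqref{eq:relation}, with $x=1/y$,
\begin{equation}\label{eq:express}
\bar v=h_v(x)^{-1}\sum_ip_{v,i}(x,\mu,1)\,\bar w_i
\end{equation}
for every homogeneous $v\in\cT$. Taking $v=\theta w_i$, we find that the functions $\Psi_i=y^A\bar w_i$ satisfy a linear system
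\begin{equation}\label{eq:ode}
y\partial_y\Psi_i=\sum_{i'}C_{ii'}(y)\,\Psi_{i'},\qquad C_{ii'}\in\CC(y).
\end{equation}
By \eqref{eq:wi}, the matrix $C$ has no pole at $y=0$. Hence the $\bar w_i$ converge near $0$, and the components of the $\Psi_i$ form a fundamental solution. This solution continues along all paths that avoid $0$, $\infty$ and the poles of $C$. By Lemma \ref{lem:coeff} and \eqref{eq:express}, each $y^AI_{Y,d}$ is a combination of the $\Psi_i$ with coefficients in $\CC(y)$.
\end{proof}

\section{The limit}\label{sec:limit}

\subsection{Shift operators}

Let $V$ be a smooth projective $\TT$-variety, and let $\Phi$ be a fixed component. Let $\beta_\Phi$ be the equivariant curve class that pairs with each equivariant divisor class by its weight on $\Phi$. For $\kappa\in\ZZ$, define an operator on localized series by
\begin{equation}\label{eq:shift}
(\cS^\kappa v)|_\Phi=q^{\kappa\beta_\Phi}\,\frac{v|_\Phi(\lambda+\kappa z)}{\prod_\xi(\xi)_{\kappa\,\mathrm{wt}(\xi)}} .
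\end{equation}
Here $\xi$ runs over the equivariant Chern roots of the normal bundle of $\Phi$, and $\mathrm{wt}(\xi)$ is the coefficient of $\lambda$ in $\xi$. We use the following theorem \cite[Section 2]{Ir}. For a formal point $\sigma$ of the infinite-dimensional space $H(V)$, we have
\begin{equation}\label{eq:intertwine}
\cS^\kappa\circ\MM(\sigma)=\MM(\sigma)\circ\mathbb S^\kappa(\sigma),
\end{equation}
where $\mathbb S^\kappa(\sigma)$ preserves series with coefficients in $H(V)[z]$. In particular, $\cS^\kappa$ sends tangent vectors of the cone to series with \emph{non-localized} coefficients, that is, with coefficients in $H(V)(\!(z^{-1})\!)$.

Let $W^\circ\subset W$ be the preimage of $\mathbb A^1\subset\PP^1$. On $W^\circ$ we have $[t=0]=\lambda$. By the Bia{\l}ynicki-Birula decomposition, $H(W^\circ)$ injects into the cohomology of the fixed locus. We use \eqref{eq:shift} only on the fixed components over $t=0$, where we regard $\beta_\Phi$ as a vector $(k,m)$.

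\begin{lemma}\label{lem:shift}
For $v\in\cT$, the series $\cS^\kappa v^\emptyset$ has non-localized coefficients on $W^\circ$. Its coefficients with $m_j<0$ restrict to zero on $W^\circ\setminus G_j$.
\end{lemma}

\begin{proof}
Let $V$ be $W$ or $G_j$. The fundamental solution for curves contracted by $\rho$ is the part of the full one that has degree zero for the pull-back of an ample class on $\cX\times\PP^1$. Linearize this class with weight zero over $t=0$. Then \eqref{eq:shift} preserves this degree on the fixed components over $t=0$. Taking the degree zero part of \eqref{eq:intertwine} shows that $\cS^\kappa v^\emptyset$ and $\cS^\kappa v^{\{j\}}$ are non-localized on $W^\circ$ and $G_j\cap W^\circ$, respectively.

It remains to show that these two series are compatible. This can be checked on each fixed component $\Phi$ of $W^\circ$. If $\Phi\not\subset G_j$, then $G_j$ is transversal to $\Phi$ and has weight zero on it. In this case \eqref{eq:shift} does not change $m_j$, and it multiplies both series by the same factor.

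If $\Phi\subset G_j$, then $g=G_j|_\Phi$ is a normal Chern root, of some weight $w\neq0$. Compatibility on $\Phi$ reads $v^{\{j\}}_\beta=(g)_{m_j}v^\emptyset_\beta$ for either sign of $m_j$. It is preserved because
\[
(g)_{w\kappa}\,(g+w\kappa z)_{m_j}=(g)_{m_j+w\kappa}.\qedhere
\]
\end{proof}

\subsection{Approximate solutions}

Fix an integer $\kappa\geq0$ and a homogeneous $v\in\cT$. Restrict the coefficient of $\cS^\kappa v^\emptyset$ at $(k,0)$ to $\cX^{\reg}\times\{1\}\subset W^\circ\setminus G$, non-equivariantly, and set $z=1$. Call the result $R_k(v)\in H(\cX^{\reg})$.

Define classes $\eta_k$ by $\eta_{-1}=1$ and $\eta_k=(\epsilon+k)^c\eta_{k-1}$. This determines $\eta_k$ for all $k\in\ZZ$, because $\epsilon+k$ is invertible for $k<0$. Put
\[
\ell_\kappa(v)=\sum_{k\geq-\kappa}(k+\kappa)!\;\eta_k\,R_k(v)\,x^{-k}\pmod{x^{\kappa+1}} .
\]

\begin{proposition}\label{prop:approx}
The map $\ell_\kappa$ is $H(\cX)[x]$-linear and vanishes on $\cT'$. It satisfies
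\[
\ell_\kappa(\theta v)=-x\partial_x\ell_\kappa(v),\qquad\ell_\kappa(\lambda v)=\kappa\,\ell_\kappa(v).
\]
If $v^\emptyset|_{X\times0}$ is a class $\alpha\in H(X)[z^{\pm1}]$ that does not depend on $q$ or $\lambda$, then
\[
\ell_\kappa(v)=\iota_*\alpha|_{z=1}+O(x).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:shift}, the operator $\cS^\kappa$ commutes with $\theta$, with $H(\cX)$ and with the monomials $q^\beta$, and $\cS^\kappa\lambda=(\lambda+\kappa z)\cS^\kappa$. The classes $A$ and $\lambda$ restrict to zero on $\cX^{\reg}\times\{1\}$. Hence
\[
R_k(\theta v)=kR_k(v),\qquad R_k(\lambda v)=\kappa R_k(v),\qquad R_{k-1}(xv)=(k+\kappa)(\epsilon+k)^cR_k(v).
\]
Lemma \ref{lem:shift} gives $R_k(u_jv)=0$. This proves the first two sentences.

The subvariety $X\times0$ lies in the fixed component $M$. We have $\beta_M=0$, and the normal class of $M$ restricts to $\lambda$ on $X\times0$. So $\cS^\kappa v^\emptyset$ restricts to $\alpha/(\lambda)_\kappa$ on $X\times\mathbb A^1$. Thus $\iota^*R_0(v)=\alpha/\kappa!$ at $z=1$, and $\iota^*R_k(v)=0$ for $k\neq0$. Now $\eta_0=\epsilon^c$, and $\eta_k$ is divisible by $\epsilon^c$ for $k>0$. The last claim follows from \eqref{eq:epsilon}.
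\end{proof}

\subsection{The limit formula}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
\emph{Step 1: a formal solution.} Consider unknown series $\ell_i\in xH(\cX^{\reg})[\![x]\!]$, with scalars extended to $\QQ(\lambda)$. For a homogeneous $v\in\cT$, fix a relation \eqref{eq:relation} and put
\[
\ell(v)=h_v(x)^{-1}\sum_ip_{v,i}(x,\lambda,1)\,\ell_i .
\]
We impose the following conditions, for all $i$, $l$ and $d$:
\begin{equation}\label{eq:conditions}
\ell(\theta w_i)=-x\partial_x\ell_i,\qquad
\ell(\phi_lw_i)=\phi_l\ell_i,\qquad
\ell(v_d)=\iota_*J_{X,d}(1)+O(x).
\end{equation}
Expanded in $x$, these are linear equations for the coefficients of the $\ell_i$. Each equation involves finitely many unknowns and has coefficients in $\QQ[\lambda]$.

Set $\lambda=\kappa$ and $\ell_i=\ell_\kappa(w_i)$. By \eqref{eq:wi} and Proposition \ref{prop:approx}, these series are $O(x)$. Applying $\ell_\kappa$ to \eqref{eq:relation} gives
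\[
\ell(v)\equiv\ell_\kappa(v)\pmod{x^{\kappa+1-\ord_0h_v}}.
\]
By Proposition \ref{prop:approx} and \eqref{eq:restrictX}, every finite set of the equations is therefore solvable at $\lambda=\kappa$ for all large integers $\kappa$.

If the whole system had no solution over $\QQ(\lambda)$, then a finite combination of the equations, with coefficients in $\QQ[\lambda]$, would read $0=g(\lambda)$ for a non-zero polynomial $g$. This is impossible at large integers. So there is a solution over $\QQ(\lambda)$. Since $\mu$ is transcendental, we may substitute $\lambda=\mu$ in it.

\emph{Step 2: the map $\LL$.} By the first condition in \eqref{eq:conditions}, the vector $(\ell_i)$ is a formal power series solution of \eqref{eq:ode} at $x=0$. Such a solution is multisummable in all but finitely many directions. Its sum has the formal solution as asymptotic expansion. Summation is linear over convergent series and commutes with differentiation \cite[Chapter 7]{PS}. Hence the sums $\ell_i^{\mathrm{sum}}$ solve \eqref{eq:ode} on a sector, and they satisfy the second condition in \eqref{eq:conditions}.

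The continued functions $\Psi_i$ form a fundamental solution. So there is a unique constant linear map $\LL_1:H(Y)_\CC\to H(\cX^{\reg})_\CC$ with $\LL_1\Psi_i=\ell_i^{\mathrm{sum}}$. By \eqref{eq:express} and the second condition, $\LL_1$ is $H(\cX)$-linear. By \eqref{eq:express} and the third condition, the continuation of $\LL_1(y^AI_{Y,d})$ has the asymptotic expansion
\[
\ell(v_d)=\iota_*J_{X,d}(1)+O(x).
\]

Finally, let $\mathrm{Gr}$ be the grading operator on cohomology, and put $\LL=z^{c-\mathrm{Gr}}\LL_1z^{\mathrm{Gr}}$. Homogeneity gives the statement for general $z$.
\end{proof}

\section{Connection to complete intersections and pairs}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
Let $B$ be the projective space of sections of $\mathcal V$, and let $\cX=\{(p,[s]):s(p)=0\}\subset P\times B$. This is a projective bundle over $P$, so it is smooth. Its general fibre over $B$ is a smooth deformation of $X$ in $P$. Apply Theorem \ref{thm:main}, restrict $\tau$ to $H(P)$, and push curve classes and the values of $\LL$ forward to $P$.
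\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isolated}]
The class $\alpha$ lifts to $\tilde\alpha\in H^*(\cX,\Sing\cX)=H_c^*(\cX^{\reg})$. Take $\LL_\alpha=\int\tilde\alpha\cup\LL(\cdot)$. For the one-parameter family of Section \ref{sec:intro-setup} we have $\Sing\cX\subset\Sing X_0$. If this set is finite, then every class of positive degree restricts to zero on it. By the divisor equation, any invariant of non-zero degree can be given such an insertion.
\end{proof}

Following \cite{Mi2}, we regard the ambient quantum D-module of $X$ as the cyclic module generated by $\iota_*J_X$. Let $\mathscr D$ be the ring of series $\sum_dQ^dP_d$, where each $P_d$ is a polynomial in $z$, $x$, $zx\partial_x$ and the $z\partial_{\tau_l}$.

\begin{corollary}\label{cor:dmod}
The ambient quantum D-module of $X$ is a quotient of $\mathscr D I_Y/(x,zx\partial_x)\mathscr D I_Y$.
\end{corollary}

\begin{proof}
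For $P\in\mathscr D$, let $P_0$ be obtained by setting $x$ and $zx\partial_x$ to zero. Asymptotic expansions on a sector may be differentiated. So Theorem \ref{thm:main}(3) gives $\lim_{x\to0}\LL(P\bar I_Y)=P_0\,\iota_*J_X$. Hence the map $PI_Y\mapsto P_0\,\iota_*J_X$ is well defined and surjective.
\end{proof}

We end with the smooth pairs considered in \cite{Y1}, now without any toric assumption.

\begin{corollary}\label{cor:pairs}
Let $\varphi:X_+\to X_-$ be a birational morphism of smooth projective varieties. Let $D_\pm\subset X_\pm$ be smooth prime divisors such that $|D_-|$ is base point free and
\[
K_{X_+}+D_+\sim\varphi^*(K_{X_-}+D_-).
\]
Then the conclusion of Theorem \ref{thm:ci} holds with $P=X_-$, $X=D_-$ and $Y=D_+$.
\end{corollary}

\begin{proof}
The divisor $D_0=\varphi_*D_+$ belongs to $|D_-|$. In particular, $D_+$ is not exceptional. The divisor $K_{X_+}+D_+-\varphi^*(K_{X_-}+D_0)$ is exceptional and linearly trivial, so it is zero. Hence $(X_-,D_0)$ is plt, and $D_0$ is normal \cite[Proposition 5.51]{KM}. By adjunction, $D_+\to D_0$ is a crepant resolution. Now apply Theorem \ref{thm:ci} to $\cO(D_-)$.
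\end{proof}

\begin{remark}
As explained in \cite{Y1}, the local-relative correspondence and quantum Serre duality identify the narrow relative quantum D-module of $(X_-,D_-)$ with the ambient quantum D-module of $D_-$. Corollary \ref{cor:pairs} obtains it as a limit of the quantum cohomology of $D_+$, with no nefness assumption on $D_+$. In contrast to the toric case, the series $I_{D_+}$ may involve classes that are not restricted from $X_+$.
\end{remark}

\end{document}
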